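\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,stmaryrd}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\set}[1]{\llbracket #1\rrbracket}
\renewcommand{\Re}{\operatorname{Re}}

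\title{Topological recursion for the normal matrix model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the large $N$ expansion of the normal matrix model with potential
$|z|^2-2\Re V(z)$ is computed to all orders by topological recursion. The droplet may be any
compact region with real-analytic boundary; if it is disconnected, the filling fractions are
fixed. The spectral curve is the Schottky double of the complement of the droplet, and the
recursion is a contour form of generalized topological recursion. The $x-y$ duality is
realized as complex conjugation, and it closes the loop equations. We also obtain the genus
expansion of the free energy predicted by Wiegmann and Zabrodin, with a closed formula in
every genus $g\geq 2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The genus expansion of the normal matrix model}
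The eigenvalues of a random normal matrix form a planar Coulomb gas with density proportional to
\begin{equation}\label{eq:gas}
\prod_{i<k}|\lambda_i-\lambda_k|^2\prod_{i=1}^N e^{-Q(\lambda_i)/\hbar},
\qquad Q(z)=|z|^2-2\Re V(z),
\end{equation}
where $V$ is holomorphic and a cut-off is imposed~\cite{EF}. As $\hbar\to0$ with $N\hbar$
fixed, they fill a compact set, the droplet, with constant density. Wiegmann and
Zabrodin~\cite{WZ} predicted that the free energy is a series in $\hbar^2$ and computed two
of its terms. As a formal series in the coefficients of $V$, the model is a two-matrix model,
which Chekhov, Eynard, and Orantin (CEO) solved by topological recursion~\cite{CEO,EO}.

This raises the question whether the convergent integral, for an arbitrary droplet, has a
genus expansion computed by topological recursion. For the Hermitian one-matrix model this is
a theorem~\cite{APS,BG}. In the plane, the closest results are the following.
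\begin{itemize}
\item The leading covariance of linear statistics and their Gaussian limit are
known~\cite{AHM}. Higher cumulants are studied in~\cite{BLS}.
\item Hedenmalm and Wennman~\cite{HW} proved a complete expansion of the planar orthogonal
polynomials for general analytic potentials. Their coefficients come from a sequence of scalar
Riemann--Hilbert problems on a Schottky double.
\item The free energy has been expanded through the constant term, and in some cases further,
for radial potentials~\cite{BKS,ACC} and for quadratic potentials with a point
charge~\cite{BSY,BYY}. Rougerie~\cite{Rou} computed its change when small holes are moved or added.
\end{itemize}
None of these identifies the coefficients of all orders with topological recursion, and there
are two obstacles to doing so. First, the usual loop equation does not close: it involves the
two-point function inside the droplet at microscopic distances~\cite[Section 5]{WZ}. Second,
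a general droplet has no algebraic spectral curve. The functions $x$ and $y$ coexist only near
the boundary, so there are no ramification points at which to take residues.

\subsection{Closing the loop equations by \texorpdfstring{$x-y$}{x-y} duality}
Both obstacles are removed by an idea of Alexandrov, Bychkov, Dunin-Barkowski, Kazarian, and
Shadrin~\cite{ABDKS}. Their generalized topological recursion divides the special points of a
curve into two sets. The differentials are required to be regular on one set, and their $x-y$
duals on the other. They also observed that the resulting recursion is an integral over a
contour separating the two sets~\cite[Section 5.2]{ABDKS}.

We keep the contour and forget the points. The contour is the boundary of the droplet, with
$x=z$ and $y=\bar z$ on it. The cumulants of $\sum_i(x-\lambda_i)^{-1}$ are holomorphic on one
half of the Schottky double, and those of $\sum_i(y-\bar\lambda_i)^{-1}$ on the other. A
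linear statistic can be integrated by parts in $\lambda_i$ or in $\bar\lambda_i$. The equality
of the two results is the $x-y$ duality. It involves only observables outside the droplet, and
it forms a closed system that can be solved with rough a priori bounds.

\subsection{Results and scope}
Theorem~\ref{th:main} identifies all cumulants of the two resolvents, and the mean of every
real-analytic linear statistic, with the output of the recursion. Theorem~\ref{th:free} gives
the genus expansion of the free energy. Neither needs a small parameter, a symmetry, or a
restriction on the topology of the droplet. For rational $V'$ and a generic droplet the
recursion is that of CEO (Corollary~\ref{cor:CEO}).

We do not treat singular boundaries, other temperatures, or non-constant $\Delta Q$; in the
last case odd powers of $\hbar$ are expected~\cite{WZ}. For a disconnected droplet we fix the
number of particles in each component.

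Several tools are borrowed. Replacing $\bar z$ by a derivative is the lowest Landau level rule
of~\cite{GJ}, and sums of shift operators are written as contour integrals as in~\cite{BC}.
The iteration of loop equations follows the strategy of~\cite{APS,BG}. The use of the Schottky
double for multiply connected domains goes back to~\cite{KMZ}. Lemma~\ref{lem:hole} extends to
general droplets the mechanism used in~\cite{Rou}.

\subsection{Organization of the paper}
Section~\ref{sec:def} defines the model and the recursion and states the theorems.
Section~\ref{sec:xy} derives the $x-y$ duality for the gas. In Section~\ref{sec:loop} we solve
it and prove Theorem~\ref{th:main}. Section~\ref{sec:free} proves Theorem~\ref{th:free}, and
Section~\ref{sec:ex} treats algebraic droplets and low orders.

\subsection{Notation}
\begin{itemize}
\item $\set n=\{1,\dots,n\}$, and $z_I=\{z_i\}_{i\in I}$.
\item $[u^k]$ extracts a coefficient, $\cS(u)=2u^{-1}\sinh(u/2)$, and
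$(d\frac1{dy})\,\omega=d(\omega/dy)$.
\item $\partial,\bar\partial$ are the Wirtinger derivatives, and $dA$ is the area element.
\item $C,c$ are positive constants, and $O(\hbar^\infty)$ means $O(\hbar^K)$ for all $K$. The
sign $\sim$ denotes an asymptotic expansion as $\hbar\to0$.
\end{itemize}

\section{Topological recursion on the Schottky double}\label{sec:def}

\subsection{Droplets and the Coulomb gas}

\begin{definition}
A \emph{droplet} is a compact region $S\subset\C$ bounded by finitely many disjoint
real-analytic Jordan curves. We write $S_j$ for its components, $\chi$ for its Euler
characteristic, $\Gamma$ for its oriented boundary, and $d\mu=\pi^{-1}1_S\,dA$. The droplet is
\emph{quantized} if $\mu(S_j)=\hbar N_j$ with integers $N_j$; then $N=\sum_jN_j$. In a
\emph{family} of droplets the boundary curves have parametrizations that are jointly
real-analytic in the point and in finitely many parameters.
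\end{definition}

All estimates below are uniform over the quantized droplets of a compact family.

Put $U(z)=\int\log|z-\xi|^2d\mu(\xi)$. This function is $C^1$, and inside $S$ we have
$\partial U=\bar z-V'(z)$ with $V'$ holomorphic. Let $Y$ be the Schwarz function, which is
holomorphic near $\Gamma$ and equals $\bar z$ on $\Gamma$. By Morera's theorem $V'$ continues
across $\Gamma$, and
\begin{equation}\label{eq:Y}
Y(x)=V'(x)+\int\frac{d\mu(\xi)}{x-\xi}\qquad\text{for $x\notin S$ near $\Gamma$.}
\end{equation}
Hence $U|_S$ continues to a real-analytic function $Q$ near $S$, with $\partial Q=\bar z-V'$.
The difference $R=Q-U$ vanishes on $S$ together with its gradient, and $\partial\bar\partial R=1$
outside $S$. So $R>0$ off $S$ near $\Gamma$.

Choose disjoint compact neighborhoods $\Omega_j$ of the $S_j$, with union $\Omega$. Extend $Q$
continuously to $\Omega$, allowing the value $+\infty$, so that $R>0$ on $\Omega\setminus S$.
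The choices will not matter. For a quantized droplet put
\begin{gather}
Z=\frac1{\prod_jN_j!}\int_{\prod_j\Omega_j^{N_j}}\prod_{i<k}|\lambda_i-\lambda_k|^2
\prod_ie^{-Q(\lambda_i)/\hbar}dA(\lambda_i),\\
\cZ(S)=(2\pi^3\hbar)^{-N/2}e^{I(S)/\hbar^2}Z,\qquad I(S)=\tfrac12\int U\,d\mu .
\end{gather}
The exponential factor removes the genus zero term. We write $\PP$, $\E$, and $\kappa$ for the
corresponding probability, expectation, and joint cumulants.

\begin{remark}
Conversely, suppose that a potential as in~\eqref{eq:gas} has its equilibrium measure on a
droplet, with strict variational inequality off the droplet. Then it is of the above form up
to an additive constant. For connected $S$ we thus have the ordinary normal matrix model, with
$\hbar=\mu(S)/N$.
\end{remark}

Define the fluctuation measure and the two centered resolvents by
\[
\nu=\sum_i\delta_{\lambda_i}-\frac\mu\hbar,\qquad
J(x)=\int\frac{d\nu(\xi)}{x-\xi},\qquad J^\vee(y)=\int\frac{d\nu(\xi)}{y-\bar\xi}.
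\]
The \emph{correlators} of the model are
\begin{multline}\label{eq:corr}
\mathbf w_{m,n}=\kappa\bigl(J(x_1)dx_1,\dots,J(x_m)dx_m,J^\vee(y_1)dy_1,\dots,J^\vee(y_n)dy_n\bigr)\\
+\delta_{m,2}\delta_{n,0}\frac{dx_1dx_2}{(x_1-x_2)^2}
+\delta_{m,0}\delta_{n,2}\frac{dy_1dy_2}{(y_1-y_2)^2}.
\end{multline}

\subsection{Initial data of the recursion}
Let $D^+$ be $\C P^1\setminus S$ with the coordinate $x=z$. Let $D^-$ be a second copy of it
with the coordinate $y=\bar z$. The \emph{Schottky double} $\Sigma=D^+\cup\Gamma\cup D^-$ is a
compact Riemann surface, with one component for each component of $D^+$. As an oriented curve,
$\Gamma=\partial D^-$. In a collar of $\Gamma$ both $x$ and $y$ are holomorphic local
coordinates, related by $y=Y(x)$.

Let $B$ be the Bergman kernel of $\Sigma$ with zero periods along all components of $\Gamma$.
It vanishes when its arguments lie on different components of $\Sigma$.

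\subsection{Definition of the recursion}
We recall the extended differentials of~\cite[Section 2.3]{ABDKS}. Given series
$\omega_n=\sum_g\hbar^{2g-2+n}\omega_n^{(g)}$, with the term $(g,n)=(0,1)$ omitted, put
\begin{align}
\cT_I(z,u)&=\sum_{k\ge1}\frac1{k!}\Bigl(\int_{x-u\hbar/2}^{x+u\hbar/2}\Bigr)^{k}
\Bigl(\omega_{k+|I|}(\tilde z_{\set k},z_I)
-\delta_{I,\emptyset}\delta_{k,2}\frac{d\tilde x_1d\tilde x_2}{(\tilde x_1-\tilde x_2)^2}\Bigr)
\label{eq:T}\\
&\qquad+\delta_{I,\emptyset}\,u\bigl(\cS(u\hbar\partial_x)-1\bigr)y,\notag\\
\cW_n(z,u;z_{\set n})&=\frac{dx}{u\hbar}\,e^{\cT_\emptyset}
\sum_{\set n=\sqcup_\alpha I_\alpha,\ I_\alpha\neq\emptyset}\ \prod_\alpha\cT_{I_\alpha},\label{eq:W}\\
\bar\omega_{n+1}(z,z_{\set n})&=-\sum_{r\ge1}\bigl(-d\tfrac1{dy}\bigr)^r[u^r]\cW_n .\label{eq:bar}
\end{align}
Here $z$ lies in the collar, $x=x(z)$, $y=y(z)$, and the integrals over $\tilde z_{\set k}$
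are expanded in $\hbar$. Note that $[u^0]\cW_n=\omega_{n+1}$. Every term with a positive power
of $u$ carries an explicit factor $\hbar$. Therefore each coefficient of $\bar\omega_{n+1}$
depends only on coefficients of the $\omega$'s of lower order in $\hbar$.

\begin{definition}\label{def:TR}
The \emph{differentials of topological recursion} of the droplet $S$ are $\omega^{(0)}_2=B$
and, for $2g-1+n>0$ and $z,z_1,\dots,z_n\in D^+$,
\begin{equation}\label{eq:TR}
\omega^{(g)}_{n+1}(z,z_{\set n})=\frac1{2\pi\ii}\oint_{\tilde z\in\Gamma}
\bar\omega^{(g)}_{n+1}(\tilde z,z_{\set n})\int^{\tilde z}B(\cdot,z).
\end{equation}
\end{definition}

\begin{remark}\label{rem:local}
The constants of integration are irrelevant, since $\bar\omega_{n+1}$ is exact. Pushing the
contour into $D^-$ shows inductively that these differentials are holomorphic on $D^+$
together with the collar, in all arguments jointly. So the recursion is well defined. It runs
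separately on each component of $\Sigma$.
\end{remark}

Given a two-index system $\omega_{m,n}$ on $(D^+)^m\times(D^-)^n$, we define $\cW_{m,n}$ by the
same formulas~\eqref{eq:T}--\eqref{eq:W}. It has $m$ spectator points in $D^+$ and $n$ in
$D^-$, and the integration variables belong to the first group. Finally, put
\begin{equation}\label{eq:Theta}
\Theta=\sum_{r\ge1}(-\partial_y)^{r-1}\frac{[u^r]\cW_0}{dy}=\sum_{g\ge1}\hbar^{2g-1}\Theta_g,
\qquad\text{so that}\quad d\Theta=\bar\omega_1 .
\end{equation}
For example, with $\tilde B=B-dx_1dx_2/(x_1-x_2)^2$,
\begin{equation}\label{eq:Theta1}
\Theta_1=\frac12\frac{\tilde B(z,z)}{dx\,dy}-\frac1{24}\partial_y^2\partial_xy .
\end{equation}

\subsection{Main statements}
We identify a real-analytic function $\phi$ near $S$ with its holomorphic extension
$\phi(x,y)$ to a neighborhood of $L=\{(z,\bar z):z\in S\}\subset\C^2$. Let $\phi^\hbar$ be the
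formal series $e^{\frac\hbar2\partial_x\partial_y}\phi$. Let $\Gamma^\pm\subset D^\pm$ be
contours close to $\Gamma$ and oriented like it. For $1$-forms $P$ depending on $u$ or $v$, put
\[
\langle P,\phi\rangle^+=\frac1{2\pi\ii}\oint_{\Gamma^+}\sum_{k\ge0}[u^k]P\cdot\partial_y^k\phi,
\qquad
\langle P,\phi\rangle^-=\frac1{2\pi\ii}\oint_{\Gamma^-}\sum_{k\ge0}[v^k]P\cdot\partial_x^k\phi .
\]
Here the partial derivatives of $\phi$ are taken in $\C^2$ and then restricted to the curve.

\begin{theorem}\label{th:main}
Locally uniformly on $(D^+)^m\times(D^-)^n$, the correlators have asymptotic expansions
\[
\mathbf w_{m,n}\sim\omega_{m,n}=\sum_{\substack{g\geq0\\2g-2+m+n\ge0}}\hbar^{2g-2+m+n}\,\omega^{(g)}_{m,n}.
\]
Moreover:
\begin{enumerate}[\rm(i)]
\item $\omega^{(g)}_{m,0}=\omega^{(g)}_m$ are the differentials of Definition~\ref{def:TR}.
\item The remaining coefficients are given by the $x-y$ duality relation
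\begin{equation}\label{eq:xy}
\omega_{m,n+1}=-\sum_{r\ge0}\bigl(-d\tfrac1{dy}\bigr)^r[u^r]\cW_{m,n},
\end{equation}
in the sense of analytic continuation across $\Gamma$ in the new variable.
\item For every $\phi$ that is real-analytic near $S$,
\[
\E\sum_i\phi(\lambda_i)\sim\frac1\hbar\int\phi^\hbar d\mu+\langle\cW_0,\phi^\hbar\rangle^+ .
\]
\end{enumerate}
\end{theorem}

Relation~\eqref{eq:xy} is the two-index form of the duality in~\cite{ABDKS1}
and~\cite[Section 3.2]{ABDKS}. So the $x-y$ dual of $\omega_n$ is its complex conjugate.

In a family of droplets, the derivative $\dot\mu$ of $\mu$ is a measure on $\Gamma$. Its
density is the outward normal velocity divided by $\pi$.

\begin{theorem}\label{th:free}
There is a function $F_1$ on the set of droplets such that
\begin{equation}\label{eq:free}
\log\cZ(S)\sim\frac\chi{12}\log\hbar+\sum_{g\ge1}\hbar^{2g-2}F_g(S),
\end{equation}
where
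\begin{equation}\label{eq:Fg}
F_g(S)=\frac1{4g-4}\oint_\Gamma\Theta_g\,\frac{y\,dx-x\,dy}{2\pi\ii},\qquad g\ge2 .
\end{equation}
In every family of droplets, $\dot F_g=-\int_\Gamma\Theta_g\,d\dot\mu$ for all $g\ge1$.
\end{theorem}

The logarithmic term is the one predicted in~\cite{JMP}. The two theorems are proved in
Sections~\ref{sec:loop} and~\ref{sec:free}.

\section{\texorpdfstring{$x-y$}{x-y} duality for the Coulomb gas}\label{sec:xy}

\subsection{A priori estimates}
Let $\|\nu\|$ be the supremum of $|\nu(f)|$ over $1$-Lipschitz functions $f$. Part (a) of the
next lemma is standard, cf.~\cite{CHM}; we include its short proof.

\begin{lemma}\label{lem:apriori}
{\rm(a)} $\PP(\|\nu\|>r)\le\exp(CN\log N-cr^2)$ for all $r>0$.

{\rm(b)} Fix $\delta>0$, and let $\lambda_i$ be one of the particles in $\Omega_j$. Uniformly
for $z\in\Omega_j$ at distance at least $\delta$ from $S$,
\[
\E\,\frac{\prod_{b\ne i}(|z-\lambda_b|+\hbar)^2\,e^{-Q(z)/\hbar}}
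{\int_{\Omega_j}\prod_{b\ne i}|\xi-\lambda_b|^2e^{-Q(\xi)/\hbar}dA(\xi)}=O(e^{-c/\hbar}).
\]
\end{lemma}

\begin{proof}
(a) The density of $\PP$ is proportional to $e^{-H}$, where
\[
H=-\frac12\iint_{z\ne\xi}\log|z-\xi|^2d\nu(z)d\nu(\xi)+\frac1\hbar\sum_iR(\lambda_i).
\]
For independent uniform points in the $S_j$ the mean of $H$ is $O(N)$. By Jensen's inequality,
$\int e^{-H}\ge e^{-CN}$.

Let $\nu_*$ be obtained from $\nu$ by spreading each particle over a circle of radius $\hbar$.
This does not increase the pair interactions. It adds self-energies of total size
$O(N\log N)$, and it changes the interaction with $\mu/\hbar$ by $O(N)$. So the logarithmic
energy $\mathcal E$ of $\nu_*$ is at most $H+CN\log N$. Since $\nu_*$ has mass zero,
$\mathcal E$ is a positive multiple of the Dirichlet integral of its potential. After cutting
off the test function, Cauchy--Schwarz gives $\|\nu\|\le C+C\mathcal E^{1/2}$. Thus
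$H\ge c\|\nu\|^2-CN\log N$, and (a) follows.

(b) Fix $\eta>0$ and consider the event $\hbar\|\nu\|\le\epsilon$, with $\epsilon$ small in
terms of $\eta$. Bound $\log(|z-\cdot|+\hbar)$ by the Lipschitz function
$\log(|z-\cdot|+\eta')$, with $\eta'$ small. This shows that the numerator is at most
$e^{(\eta-R(z))/\hbar}$. Jensen's inequality for the uniform measure on $S_j$, whose potential
is Lipschitz, shows that the denominator is at least $e^{-\eta/\hbar}$. We choose $3\eta$
smaller than the lower bound for $R(z)$. The complementary event has probability
$O(e^{-c/\hbar^2})$ by (a), and on it the same two estimates bound the ratio by $e^{C/\hbar}$.
\end{proof}

By (a), we have
\begin{equation}\label{eq:rough}
\E\|\nu\|^d=O(\hbar^{-2d/3}),\qquad\PP(\|\nu\|>\hbar^{-3/5})=O(\hbar^\infty).
\end{equation}
The quantity in (b) dominates the density of $\lambda_i$ at $z$. So shrinking $\Omega$
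multiplies $Z$ by $1+O(\hbar^\infty)$, and it changes the expectation of a variable of size
$\hbar^{-C}$ by $O(\hbar^\infty)$.

We may therefore take for $\Omega$ the $\delta$-neighborhood of $S$, with $\delta$ so small
that all functions at hand are analytic on the $3\delta$-neighborhood. We take for
$\Gamma^\pm$ the two copies of the boundary of the $2\delta$-neighborhood. Since
$\nu(\Omega_j)=0$ for all $j$, the form $J\,dx$ is holomorphic outside $\Omega$, including at
infinity, and has zero periods along all components of $\Gamma^+$. The same holds for
$J^\vee dy$ and $\Gamma^-$.

\subsection{The Ward identity}
A \emph{monomial} of degree $d$ is a product $G=\nu(f_1)\cdots\nu(f_d)$, where each $f_a$ is
independent of $\hbar$ and is holomorphic or antiholomorphic near $S$. An \emph{observable} of
degree at most $d$ is a finite sum of integrals of monomials of degree at most $d$ against
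finite measures. We require its test functions to be uniformly bounded on a common
neighborhood of $S$. Our estimates for monomials are uniform over such sets of test functions,
so they extend to observables.

Let $G[\xi,\xi']$ be obtained from $G$ by replacing $\nu(f_a)$ with
$\nu(f_a)+f_a(\xi')-f_a(\xi)$ for each holomorphic $f_a$. For $x\in\Gamma^+$ define
\begin{multline}\label{eq:sW}
\sW(u,\epsilon)G=\frac{dx}{u\epsilon}
\exp\Bigl(u\bigl(\cS(u\epsilon\partial_x)-1\bigr)Y(x)+u\epsilon\,\cS(u\epsilon\partial_x)J(x)\Bigr)\,
G\bigl[x-\tfrac{u\epsilon}2,x+\tfrac{u\epsilon}2\bigr]\\
=\sum_{r\ge-1}\epsilon^r\,\sW_rG .
\end{multline}
Here $u\epsilon\,\cS(u\epsilon\partial_x)$ acts as integration from $x-u\epsilon/2$ to
$x+u\epsilon/2$. The coefficients have the following properties.
\begin{itemize}
\item $\sW_{-1}G=G\,dx/u$.
\item $\sW_0G=(JG+G')\,dx$, where $G'$ is an observable of degree at most $d-1$.
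\item For $r\ge1$, $\sW_rG$ is a polynomial in $u$ without constant term. Its coefficients are
observables of degree at most $d+r+1$.
\end{itemize}
In particular, by~\eqref{eq:rough}, the coefficients of $\hbar^r\,\E\,\sW_rG$ are
$O(\hbar^{r/3-d-1})$. Define $\sW^\vee_rG$ on $\Gamma^-$ in the same way, exchanging $x$ with
$y$, $u$ with $v$, $J$ with $J^\vee$, and holomorphic with antiholomorphic test functions.

\begin{proposition}\label{prop:ward}
Let $G$ be a monomial of degree $d$, and let $\phi$ be real-analytic near $S$. Then
\begin{align}
\E\Bigl[G\sum_i\phi(\lambda_i)\Bigr]-\frac{\E G}\hbar\int\phi^\hbar d\mu
&\approx\sum_{r\ge0}\hbar^r\langle\E\,\sW_rG,\phi^\hbar\rangle^+\label{eq:ward1}\\
&\approx-\sum_{r\ge0}\hbar^r\langle\E\,\sW^\vee_rG,\phi^\hbar\rangle^- .\label{eq:ward2}
\end{align}
The sign $\approx$ means that if the sum over $r$ and the series $\phi^\hbar$ are cut after
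$\hbar^K$, then the error is $O(\hbar^{K/3-d-1})$. This is uniform for $\phi$ holomorphic and
bounded by $1$ on a given neighborhood $\cN$ of $L$.
\end{proposition}

\begin{proof}
Complex conjugation turns~\eqref{eq:ward1} into~\eqref{eq:ward2}, so we prove the former.

\emph{Step 1: integration by parts.} Let $\phi=\psi(x)y^k$ with $\psi=x^l$ and
$k+l\le A\log N$, where $A$ is fixed. Freeze all particles except $\lambda_i=z\in\Omega_j$,
and put $p(z)=\prod_{b\ne i}(z-\lambda_b)$. Write $G\psi|p|^2=F\bar F_*$, where $F$ is the
product of $\psi$, $p$, and the holomorphic factors of $G$. Both $F$ and $F_*$ are holomorphic
in $z$. With $\nabla=\hbar\partial+V'$ we have
\[
\hbar\partial\bigl(\bar z^{k-1}F\bar F_*e^{-Q/\hbar}\bigr)
=\bar z^{k-1}(\nabla F-\bar zF)\bar F_*e^{-Q/\hbar}.
\]
So $k$ integrations by parts replace $\bar z^kF$ with $\nabla^kF$. Note that
\[
\nabla^aF(z)=a!\,[u^a]\,F(z+u\hbar)\exp\Bigl(\hbar^{-1}\!\int_z^{z+u\hbar}V'\Bigr).
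\]
Cauchy's estimate on $|u|=1$ bounds this by
$a!\,C^{l+1}(CN)^d\prod_{b\ne i}(|z-\lambda_b|+\hbar)$. By Lemma~\ref{lem:apriori}(b), the
terms on $\partial\Omega_j$ contribute at most $k!\,C^{k+l}N^Ce^{-c/\hbar}=O(\hbar^\infty)$.
Summing over $i$, we get
$\E[G\sum_i\phi(\lambda_i)]=k!\,[u^k]\,\E\Psi(u)+O(\hbar^\infty)$, where
\[
\Psi(u)=\sum_i\psi(\lambda_i+u\hbar)\,G[\lambda_i,\lambda_i+u\hbar]\,
\exp\Bigl(\hbar^{-1}\!\int_{\lambda_i}^{\lambda_i+u\hbar}V'\Bigr)
\prod_{b\ne i}\frac{\lambda_i+u\hbar-\lambda_b}{\lambda_i-\lambda_b}.
\]

\emph{Step 2: the contour integral.} The last product is the residue at $\xi=\lambda_i$ of
$(u\hbar)^{-1}\prod_b(\xi+u\hbar-\lambda_b)/(\xi-\lambda_b)$. By~\eqref{eq:Y}, near $\Gamma^+$
we have $V'+\hbar\sum_b(x-\lambda_b)^{-1}=Y+\hbar J$. The residue theorem and the substitution
$\xi=x-u\hbar/2$ give the exact formula
\begin{equation}\label{eq:Psi}
\Psi(u)=\frac1{2\pi\ii}\oint_{\Gamma^+}\psi\bigl(x+\tfrac{u\hbar}2\bigr)e^{uY(x)}\,\sW(u,\hbar)G .
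\end{equation}
We extract $k!\,[u^k]$ by Cauchy's formula on the circle $|u|=\max(k,1)$.

On the event $\|\nu\|\le\hbar^{-3/5}$, the exponent in~\eqref{eq:sW} is bounded for
$|\epsilon|\le\hbar^{2/3}$. So $u\epsilon\,\sW(u,\epsilon)G=O(\hbar^{-d})$ on this disc. Hence
at $\epsilon=\hbar$ the terms with $r>K$ sum to $O(\hbar^{K/3-d-1})$. Off this event, the
integrand in~\eqref{eq:Psi} and its truncation are bounded by a power of $N$, so they
contribute $O(\hbar^\infty)$ by~\eqref{eq:rough}.

We have $\psi(x+u\hbar/2)e^{uy}=e^{\frac\hbar2\partial_x\partial_y}\bigl(\psi(x)e^{uy}\bigr)$.
Thus the terms with $r\ge0$ give the right side of~\eqref{eq:ward1}. In the term $r=-1$ we
move the contour to $\Gamma$, and Stokes' theorem turns it into
$\hbar^{-1}G\int\phi^\hbar d\mu$. Finally, $k!\le k^k$ and
$|\psi(x+u\hbar/2)e^{uY}|\le C_0^{k+l+1}$ on the contours. So~\eqref{eq:ward1} holds for this
$\phi$, with $\phi^\hbar$ not truncated, and with the error
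\begin{equation}\label{eq:polyerr}
O\bigl(C_0^{k+l}\,\hbar^{K/3-d-1}\bigr).
\end{equation}
The constant $C_0$ does not depend on $A$ or $K$.

\emph{Step 3: analytic test functions.} Compact subsets of the real plane $\{y=\bar x\}$ are
polynomially convex. We use the quantitative Oka--Weil theorem~\cite{Sic} in the following
form. There are a neighborhood $\cN'$ of $L$ and constants $C$ and $\vartheta<1$ such that
every $\phi$ holomorphic and bounded by $1$ on $\cN$ is approximated on $\cN'$ within
$C\vartheta^M$ by a polynomial $P$ of degree at most $M$. (To see the uniformity, extend
$\phi$ from a polynomial polyhedron to a polydisc by Oka's theorem and truncate the Taylor
series.)

Take $\delta$ so small that the lifts of $\Omega$ and $\Gamma^+$ to $\C^2$ lie in $\cN'$.
Given $K$, take $M=\lfloor A\log N\rfloor$ with $A$ so large that $\vartheta^M=O(\hbar^K)$.
The polynomial $P$ is bounded on $\cN'$, so the absolute values of its coefficients sum to at
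most $C^M$. By~\eqref{eq:polyerr}, the identity holds for $P$ with error
$O(\hbar^{K/3-d-1})$, provided that we cut the sum over $r$ at a sufficiently large fixed $K'$.

By Cauchy's estimates, the term of order $s$ in $P^\hbar$ is $O(s!\,(C\hbar)^s)$ on a smaller
neighborhood, and it vanishes for $s>M$. So $P^\hbar$ is bounded there and differs from its
truncation by $O(\hbar^{K+1})$, and the same is true of its derivatives. Consequently the
terms with $K<r\le K'$ are $O(\hbar^{K/3-d-1})$. In the remaining finitely many terms we
replace $P$ with $\phi$, at a cost $O(\hbar^{K-d-1})$.
\end{proof}

The equality of~\eqref{eq:ward1} and~\eqref{eq:ward2} is the loop equation that we use. It is
a probabilistic counterpart of the parametric $x-y$ relation of~\cite{ABDKS1}.

\section{Loop equations and identification with topological recursion}\label{sec:loop}

\subsection{Existence of the expansion}
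The linear part of the loop equation is inverted by solving a Dirichlet problem on each side
of $\Gamma$.

\begin{lemma}\label{lem:dir}
Let $O$ be either the interior of $S$ or $\C P^1\setminus S$. A function $f$ that is
holomorphic in a collar of $\Gamma$ can be written on $\Gamma$ as $p+\bar q+e$. Here $p,q$ are
holomorphic in a neighborhood of $\overline O$, and $e$ is locally constant on $\Gamma$. The
neighborhood depends only on the collar, and $p,q,e$ are bounded by $C\sup|f|$.
\end{lemma}

\begin{proof}
Solve the Dirichlet problem in $O$. Subtract a combination of the harmonic measures of the
boundary curves so that the conjugate periods vanish. What remains has the form $p+\bar q$.
The boundary relation continues $p$ and $q$ across $\Gamma$ by reflection. The bounds follow
from the Schauder estimates.
\end{proof}

\begin{proposition}\label{prop:exist}
For every observable $G$ there is an asymptotic expansion $\E G\sim\sum_{k\ge0}c_k\hbar^k$. It
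is uniform for test functions bounded on a given neighborhood of $S$.
\end{proposition}

\begin{proof}
Let $f$ be holomorphic near $S$. Apply Lemma~\ref{lem:dir} first outside and then inside $S$.
On $\Gamma$ this gives
\[
f=p+\bar q+e,\qquad\bar q=\phi_1+\bar\phi_2+e'.
\]
The function $\phi=\phi_1+\bar\phi_2$ is harmonic near $S$, so $\phi^\hbar=\phi$. In the
collar of $\Sigma$, and up to locally constant functions, $\phi$ equals $f-p$ and also equals
$\bar q$. Now $p$ is holomorphic on $D^+$, and $\bar q$ is holomorphic on $D^-$. Since $J\,dx$
and $J^\vee dy$ have zero periods, we obtain
\[
\frac1{2\pi\ii}\oint_{\Gamma^+}\phi\,J\,dx=\nu(f),\qquad\oint_{\Gamma^-}\phi\,J^\vee dy=0 .
\]
Let $G$ be a monomial of degree $d$. Equating~\eqref{eq:ward1} and~\eqref{eq:ward2} for this
$\phi$, we find
\begin{equation}\label{eq:step}
\E[\nu(f)G]\approx\E G_0+\sum_{r\ge1}\hbar^r\,\E G_r,
\qquad\deg G_0\le d-1,\quad\deg G_r\le d+r+1 .
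\end{equation}
Here the $G_r$ are observables that do not depend on $\hbar$. By conjugation, such a relation
also holds for antiholomorphic $f$.

Assign the weight $k-2d'/3$ to a term $\hbar^k\,\E G$ with $G$ homogeneous of degree $d'$.
By~\eqref{eq:rough}, a term of weight $w$ is $O(\hbar^w)$. Relation~\eqref{eq:step} replaces a
term of positive degree, to any prescribed accuracy, with finitely many terms whose weights
are larger by at least $1/3$. After finitely many rounds, every term either has degree zero or
has weight at least $K$. The terms of degree zero are constants times nonnegative integer
powers of $\hbar$. Each round shrinks the neighborhood of $S$ on which the test functions are
bounded. This is harmless, because $\delta$ may depend on $K$.
\end{proof}

\subsection{Identification of the coefficients}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Proposition~\ref{prop:exist}, $\mathbf w_{m,n}$ has a locally uniform expansion
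$\omega_{m,n}$ in nonnegative powers of $\hbar$. Its coefficients are holomorphic on
$(D^+)^m\times(D^-)^n$, apart from the double poles displayed in~\eqref{eq:corr}. They have
zero periods in each variable. Let $\cW_{m,n}$ be built from this system, and let
$\cW^\vee_{m,n}$ be its mirror image under the exchange of $x$ and $y$. Then
$[v^0]\cW^\vee_{m,n}=\omega_{m,n+1}$.

Take $G=\exp\bigl(\sum_a\alpha_aJ(x_a)+\sum_b\beta_bJ^\vee(y_b)\bigr)$ with commuting
parameters satisfying $\alpha_a^2=\beta_b^2=0$. This is an observable, and
\[
G[\xi,\xi']=G\exp\sum_a\alpha_a\int_\xi^{\xi'}\frac{dx}{(x-x_a)^2}.
\]
Expand the expectation of~\eqref{eq:sW} in cumulants. The coefficient of
$\prod\alpha_a\prod\beta_b$ in $\sum_r\hbar^r\,\E[\sW_rG]/\E G$, multiplied by
$\prod dx_a\prod dy_b$, is exactly $\cW_{m,n}$. The double pole of $\omega_{2,0}$ is supplied
by the factor just displayed. The same argument applies to $\sW^\vee$. Thus~\eqref{eq:ward1}
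with $G=1$ gives (iii), once (i) is known.

On polynomials the map $\phi\mapsto\phi^\hbar$ is invertible. So Proposition~\ref{prop:ward}
gives, order by order in $\hbar$,
\begin{equation}\label{eq:functional}
\langle\cW_{m,n},\phi\rangle^++\langle\cW^\vee_{m,n},\phi\rangle^-=0
\end{equation}
for every polynomial $\phi(x,y)$. The contours can be moved arbitrarily close to $\Gamma$, and
the set $\{(z,\bar z):z\in\Gamma\}$ is polynomially convex. By the Oka--Weil theorem,
\eqref{eq:functional} holds for every $\phi$ holomorphic near this set.

In particular we can take $\phi=h(y)$, where $h$ is any holomorphic function in a collar of
$\Gamma$. Then $\partial_x\phi=0$. Integrating by parts in the first term, we get
\[
\oint_{\Gamma^+}h\sum_{r\ge0}\bigl(-d\tfrac1{dy}\bigr)^r[u^r]\cW_{m,n}
+\oint_{\Gamma^-}h\,\omega_{m,n+1}=0 .
\]
Choose a coordinate $w$ in which one component of $\Gamma$ is the unit circle. Take $h=w^k$,
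$k\in\mathbb Z$, near this component and $h=0$ near the others. We see that the two sides
of~\eqref{eq:xy}, defined on opposite sides of the circle, have the same Laurent coefficients.
Hence they continue each other, which proves (ii).

For $n=0$, relation~\eqref{eq:xy} reads
\begin{equation}\label{eq:split}
\omega_{m+1,0}+\omega_{m,1}=\bar\omega_{m+1},
\end{equation}
where the right side is built from the $\omega_{k,0}$. At order $\hbar^0$ the right side
vanishes. So $[\hbar^0]\omega_{m+1,0}$ continues to all of $\Sigma$ in its first variable, with
zero periods along $\Gamma$. It has no poles except for the double pole when $m=1$. It
therefore equals $\delta_{m,1}B$.

At positive orders, multiply~\eqref{eq:split} by $\frac1{2\pi\ii}\int^{\tilde z}B(\cdot,z)$ and
integrate over $\Gamma^+$. The two forms on the left have single-valued holomorphic primitives
on $D^+$ and on $D^-$, respectively. After integration by parts, the first one is reproduced
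by the residue at $\tilde z=z$, and the second one contributes zero. This is the
recursion~\eqref{eq:TR}. It determines each coefficient from those of lower order, so (i)
follows by induction on the order in $\hbar$. Finally, \eqref{eq:xy} respects the grading by
$2g-2+m+n$, so all $\omega_{m,n}$ have the stated form.
\end{proof}

\section{The free energy}\label{sec:free}

\subsection{Deformations preserving the filling fractions}

\begin{lemma}\label{lem:var}
In a family of quantized droplets with constant $N_j$,
\[
\frac d{d\tau}\log\cZ(S_\tau)\sim-\sum_{g\ge1}\hbar^{2g-2}\int_\Gamma\Theta_g\,d\dot\mu .
\]
\end{lemma}

\begin{proof}
Locally in $\tau$ we keep $\Omega$ fixed. The function $\phi=\dot Q$ is harmonic near $S$. On
$S$ it equals the potential $\int\log|z-\xi|^2d\dot\mu(\xi)$. Since $\dot I=\int\phi\,d\mu$,
the derivative of $\log\cZ$ is $-\hbar^{-1}\E\nu(\phi)$.

Let $\phi^e$ be the same potential outside $S$. On $\Gamma$ we have $\phi^e=\phi$, and the
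Plemelj formula gives $(\bar\partial\phi-\bar\partial\phi^e)\,dy=2\pi\ii\,d\dot\mu$. Since
$\dot\mu(S_j)=0$ for all $j$, the forms $\partial\phi^e\,dx$ and $\bar\partial\phi^e\,dy$ are
holomorphic on $D^+$ and on $D^-$, respectively, and have zero periods.

The function $\partial_y\phi$ depends on $y$ only. So Theorem~\ref{th:main}(iii) and
integration by parts give
\[
2\pi\ii\,\E\nu(\phi)\sim\oint_\Gamma\phi\,\omega_{1,0}+\oint_\Gamma\Theta\,\bar\partial\phi\,dy .
\]
Let $A^+$ and $A^-$ be primitives of $\omega_{1,0}$ on $D^+$ and of $\omega_{0,1}$ on $D^-$.
By~\eqref{eq:split}, $\Theta-A^+-A^-$ is locally constant on $\Gamma$. Cauchy's theorem on
$D^+$ and then on $D^-$ yields
\[
\oint_\Gamma\phi\,\omega_{1,0}=-\oint_\Gamma A^+d\phi^e
=-\oint_\Gamma A^+\bar\partial\phi^e\,dy=-\oint_\Gamma\Theta\,\bar\partial\phi^e\,dy .
\]
Hence $\E\nu(\phi)\sim\int\Theta\,d\dot\mu$.
\end{proof}

\subsection{Drilling a hole}
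Let $\D_t=\{|z-a|^2\le t\}$, so that $\mu(\D_t)=t$. Let $t=M\hbar$ with $M$ an integer, and put
$\gamma_k=\pi\hbar^{k+1}k!$ and $\ell=t\log t-t$. The potential of the disc is
$|z-a|^2+\ell$. Therefore $I(\D_t)=t^2/4+t\ell/2$, and
$Z=e^{-M\ell/\hbar}\prod_{k<M}\gamma_k$ up to a factor $1+O(\hbar^\infty)$. The expansion of
the Barnes function gives
\begin{equation}\label{eq:disc}
\log\cZ(\D_t)\sim\zeta'(-1)+\frac1{12}\log\hbar+\sum_{g\ge1}\hbar^{2g-2}f_g(t).
\end{equation}
Here $f_1=-\frac1{12}\log t$, and $f_g=\frac{B_{2g}}{2g(2g-2)}t^{2-2g}$ for $g\ge2$, with
$B_{2g}$ the Bernoulli numbers.

\begin{lemma}\label{lem:hole}
Let $S$ be quantized, let $\D_t$ with $t=M\hbar$ lie in the interior of $S_j$, and let
$S^\circ=\overline{S\setminus\D_t}$. Then, uniformly when $S^\circ$ stays in a compact family,
\[
\cZ(S)=\cZ(S^\circ)\,\cZ(\D_t)\,\bigl(1+O(\hbar^\infty)\bigr).
\]
\end{lemma}

\begin{proof}
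For $S^\circ$ we may use the same $\Omega$ and the potential $Q-t\log|z-a|^2$. Let $Z^\circ$ be
the corresponding integral. We have $\int_{\D_t}Q\,d\mu=tQ(a)+t^2/2$, and hence
$I(S^\circ)+I(\D_t)=I(S)-tQ(a)+t\ell$. So the claim is equivalent to
\begin{equation}\label{eq:ratio}
Z^\circ\,e^{-MQ(a)/\hbar}\prod_{k<M}\gamma_k=Z\,\bigl(1+O(\hbar^\infty)\bigr).
\end{equation}

Freeze the particles outside $\Omega_j$. The remaining ones feel the potential
$\tilde Q=Q-\hbar\sum_{\lambda_b\notin\Omega_j}\log|z-\lambda_b|^2$. We work in
$L^2(\Omega_j,e^{-\tilde Q/\hbar}dA)$, and let $\Pi$ be the orthogonal projection onto the
polynomials of degree less than $N_j$.

The two conditional integrals are the Gram determinants of $(z-a)^k$ for $M\le k<N_j$ and for
$0\le k<N_j$. By Jacobi's identity, their ratio is the Gram determinant of the functionals
$p\mapsto p^{(k)}(a)/k!$, $k<M$, on these polynomials.

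Take a larger concentric disc in the interior of $S_j$, and write
$\tilde Q=|z-a|^2-2\Re\tilde V$ on it. Let $0\le\sigma\le1$ be a smooth radial cut-off
supported in this disc and equal to $1$ near $\D_t$. For $k<M$ put
\[
E_k=\sigma\,\gamma_k^{-1/2}(z-a)^ke^{-\tilde V/\hbar}.
\]
These functions are orthogonal. By the tail bound for the gamma distribution,
$1-Ce^{-c_0/\hbar}\le\|E_k\|\le1$ and $\|\bar\partial E_k\|\le Ce^{-c_0/\hbar}$. The scalar
product $(p,E_k)$ is the $k$-th Taylor coefficient of $pe^{\tilde V/\hbar}$ at $a$, multiplied
by $\gamma_k^{1/2}$ and by a number $1+O(e^{-c_0/\hbar})$. The Taylor coefficients of $p$ and
of $pe^{\tilde V/\hbar}$ are related by a triangular matrix with diagonal entries
$e^{\tilde V(a)/\hbar}$. So the ratio of the conditional integrals is
\[
e^{M\tilde Q(a)/\hbar}\prod_{k<M}\gamma_k^{-1}\cdot\mathcal D\cdot\bigl(1+O(\hbar^\infty)\bigr),
\qquad\mathcal D=\det\bigl((\Pi E_k,\Pi E_l)\bigr)_{k,l<M}\in[0,1].
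\]
In $Z^\circ$ the frozen particles carry the extra factor $\prod|\lambda_b-a|^{2M}$, which turns
$\tilde Q(a)$ into $Q(a)$. Thus~\eqref{eq:ratio} amounts to $\E\mathcal D=1+O(\hbar^\infty)$.

Let $U_j$ be the potential of $\mu|_{S_j}$, and fix a small $\eta>0$. By
Lemma~\ref{lem:apriori}(a), we have $|\tilde Q-U_j-R|\le\eta$ on $\Omega_j$, except on an event
of probability $O(\hbar^\infty)$. The function $\varphi=(1-\eta)U_j/\hbar$ is subharmonic.
H\"ormander's theorem~\cite[Theorem 4.4.2]{Hor} gives $u_k$ with
$\bar\partial u_k=\bar\partial E_k$ and
\[
\int_\C|u_k|^2e^{-\varphi}(1+|z|^2)^{-2}dA\le\int_\C|\bar\partial E_k|^2e^{-\varphi}dA .
\]
Then $E_k-u_k$ is entire. By the same bound, it is a polynomial of degree less than
$(1-\eta)N_j+1<N_j$. Since $R\ge0$, and $R=0$ on the support of $E_k$, we get
$\|u_k\|\le Ce^{(C\eta-c_0)/\hbar}$. For small $\eta$, therefore, $\Pi E_k-E_k$ is
exponentially small, and $\mathcal D=1+O(\hbar^\infty)$.
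\end{proof}

\subsection{The genus expansion}

\begin{proof}[Proof of Theorem~\ref{th:free}]
Let $\theta_g=-\int_\Gamma\Theta_g\,d\dot\mu$, regarded as a $1$-form on the parameter space of
a family. The recursion is invariant under $(x,y,u,\hbar)\mapsto(\rho x,\rho y,u/\rho,\rho^2\hbar)$.
Hence the dilation $S\mapsto\rho S$ multiplies $\Theta_g$ by $\rho^{2-4g}$ and $\theta_g$ by
$\rho^{4-4g}$. A change of variables shows that $\cZ$ is invariant under
$(S,\hbar)\mapsto(\rho S,\rho^2\hbar)$.

\emph{Step 1: round holes.} Suppose that a component of $D^+$ is the outside or the inside of
a circle $|z-a|^2=t$. By Remark~\ref{rem:local}, rotation invariance, and scaling,
$\Theta_g=c_g^\pm t^{1-2g}$ on this circle, the sign distinguishing the two cases. Apply
Lemma~\ref{lem:var} to the annuli $t\le|z|^2\le t+1$, and integrate between rational values of
$t$. The left side is known from Lemma~\ref{lem:hole} and~\eqref{eq:disc}. Since $t^{1-2g}$ and
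$(t+1)^{1-2g}$ are linearly independent, we find $c_g^\pm t^{1-2g}=-f_g'(t)$. So a round hole
contributes $-df_g(t)$ to $\theta_g$.

\emph{Step 2: the forms $\theta_g$ are closed.} Consider a family over a small ball $T$.
Enlarge it so that it contains small dilations and so that $\tau\mapsto(\mu(S_{j,\tau}))_j$ is
a submersion. Choose $t_*>0$ and a disc of squared radius $t_*$ in the interior of each $S_j$.
After shrinking $T$, for every small $\hbar$ we can find integers $n_j$ such that
\[
t_j(\tau)=\mu(S_{j,\tau})-\hbar n_j\in[t_*/4,t_*]\qquad\text{for all }\tau\in T .
\]
Remove from $S_\tau$ the concentric discs of squared radii $t_j(\tau)$. The resulting droplets
$S^\circ_\tau$ are quantized, with constant particle numbers $n_j$, and they stay in a compact
family. By Lemma~\ref{lem:var}, Remark~\ref{rem:local}, and Step 1,
\begin{equation}\label{eq:drilled}
d\log\cZ(S_\tau^\circ)\sim\sum_{g\ge1}\hbar^{2g-2}\Bigl(\theta_g-\sum_jdf_g(t_j)\Bigr).
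\end{equation}
The left side is real and exact. So each $\theta_g$ is real and closed. As the normal velocity
is an arbitrary analytic function, $\Theta_g$ is real on $\Gamma$.

\emph{Step 3: primitives.} For the dilation vector field $\mathsf e$ we have
$d\dot\mu=(y\,dx-x\,dy)/2\pi\ii$. Cartan's formula gives
$d\,\theta_g(\mathsf e)=(4-4g)\theta_g$. For $g\ge2$ this says that $dF_g=\theta_g$, with $F_g$
as in~\eqref{eq:Fg}.

For $g=1$, let $F_1$ be any primitive of $\theta_1$ on $T$. The quadratic differential
$\tilde B(z,z)$ is holomorphic on $D^+$, including at infinity, so
$\oint_\Gamma x\tilde B(z,z)/dx=0$. Then~\eqref{eq:Theta1} gives
\[
\oint_\Gamma\Theta_1\,x\,dy=\frac1{24}\oint_\Gamma d\log\frac{dy}{dx}=-\frac{\pi\ii}6\chi ,
\]
because $dy/dx=e^{-2\ii\vartheta}$, where $\vartheta$ is the tangent angle. Taking the complex
conjugate as well, we get $\theta_1(\mathsf e)=-\chi/6$. Therefore
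$F_1+\frac\chi{12}\log\hbar$ is invariant under $(S,\hbar)\mapsto(\rho S,\rho^2\hbar)$.

\emph{Step 4: the constant of integration.} Fix $K\ge1$. For quantized $S_\tau$ put
\[
\Lambda(\tau,\hbar)=\log\cZ(S_\tau)-\frac\chi{12}\log\hbar-\sum_{g=1}^K\hbar^{2g-2}F_g(S_\tau).
\]
For such $\tau$ the numbers $t_j(\tau)/\hbar$ are integers. Integrate~\eqref{eq:drilled}, and
fill the holes at both ends of the path by Lemma~\ref{lem:hole} and~\eqref{eq:disc}. The terms
$f_g(t_j)$ cancel, so $\Lambda(\tau,\hbar)-\Lambda(\tau',\hbar)=O(\hbar^{2K})$ for any two
quantized members of the family.

For each small $\hbar$ there is a quantized $\tau_\hbar$ within $O(\hbar)$ of the center of
$T$. Put $\Lambda(\hbar)=\Lambda(\tau_\hbar,\hbar)$. By Step 3, $\Lambda(\tau,\hbar)$ is
invariant under simultaneous dilation, up to $O(\hbar^\infty)$. Hence
$\Lambda(\rho^2\hbar)=\Lambda(\hbar)+O(\hbar^{2K})$, uniformly for $\rho$ in a fixed interval
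$[\rho_0,1]$. Summing a geometric series, we get $\Lambda(\hbar)=\Lambda_*+O(\hbar^{2K})$ with
a constant $\Lambda_*$ that does not depend on $K$. Adding $\Lambda_*$ to $F_1$
proves~\eqref{eq:free} on $T$.

Two families through the same droplet lie locally in a common one: write the boundaries as
normal graphs over $\Gamma$ and add the displacements. So $F_1(S)$ does not depend on the
family.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Algebraic droplets}
The following statement covers, in particular, the polynomial potentials of~\cite{EF}.

\begin{corollary}\label{cor:CEO}
Suppose that $V'$ is a rational function. Then $x$ and $y$ are meromorphic on $\Sigma$, and the
correlators $\mathbf w_{m,0}$ are computed to all orders by the generalized topological
recursion of~\cite{ABDKS} whose key points are the zeros of $dx$. If these zeros are simple and
$y$ is finite at them, this is the CEO recursion, with the sign conventions of~\cite{ABDKS}.
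\end{corollary}

\begin{proof}
By~\eqref{eq:Y}, $y$ is meromorphic on $D^+$. By reflection, $x$ is meromorphic on $D^-$. All
zeros of $dx$ lie in $D^-$, where $y$ or $1/y$ is a local coordinate. So these zeros are
exactly the points of $D^-$ that are special in the sense of~\cite[Definition 2.1]{ABDKS}.

By~\cite[Section 2.3]{ABDKS}, the poles of $\bar\omega_{n+1}$ off the diagonals lie at special
points. Inductively, the integral~\eqref{eq:TR} is then the sum of the residues at the zeros
of $dx$, which is the definition given there. The last claim is the compatibility theorem
in~\cite[Section 2.3]{ABDKS}: the two recursions agree if the zeros of $dx$ are simple and $dy$
is holomorphic and nonzero at them.
\end{proof}

\subsection{Low orders}
By Theorem~\ref{th:main}, the $n$-th cumulant of holomorphic and antiholomorphic linear
statistics is $O(N^{2-n})$ for $n\ge2$, and its corrections come in steps of $N^{-2}$. The
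first step of the recursion gives
\[
\omega^{(0)}_3(z_1,z_2,z_3)=-\frac1{2\pi\ii}\oint_{z\in\Gamma}
\frac{B(z,z_1)B(z,z_2)B(z,z_3)}{dx\,dy},
\]
which should be compared with~\cite[Eqs.~(19)--(20)]{WZ}.

For the disc we have $y=t/x$, and all $\omega_n^{(g)}$ other than $B$ vanish. A direct
computation from~\eqref{eq:Theta} gives $\Theta_1=1/(12t)$ and $\Theta_2=-1/(120t^3)$.
Formula~\eqref{eq:Fg} then yields $F_2=-1/(240t^2)$, in agreement with~\eqref{eq:disc}.

\subsection{Genus one}
As a further check, let $S$ be connected and simply connected, and let $x=f(w)$ map
$\{|w|>1\}$ conformally onto its complement, with $f(\infty)=\infty$. Put $m=wf''/f'$. We have
$\tilde B(z,z)=\frac16\{w,x\}\,dx^2$, where $\{w,x\}$ is the Schwarzian derivative. Taking the
real part of~\eqref{eq:Theta1}, we get
\[
12\,|f'|^2\,\Theta_1=1+\Re(m+wm')+\tfrac12|m|^2\qquad\text{on }|w|=1 .
\]
Write a variation as $\dot f=wf'p$, with $p$ holomorphic in $|w|\ge1$. Then
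$d\dot\mu=\pi^{-1}|f'|^2\Re p\,|dw|$, and the variation of $\log f'$ is $p+wp'+pm$. By Green's
formula, the variation of $\int_{|w|>1}|f''/f'|^2dA$ equals
$-\oint\Re p\,\bigl(2\Re(m+wm')+|m|^2\bigr)|dw|$. The variation of $\log|f'(\infty)|$ is
$\frac1{2\pi}\oint\Re p\,|dw|$. Deforming $S$ to a disc through the maps $\rho f(w/\rho)$ and
using~\eqref{eq:disc}, we find
\[
F_1=\zeta'(-1)+\frac1{24\pi}\int_{|w|>1}\Bigl|\frac{f''}{f'}\Bigr|^2dA-\frac16\log|f'(\infty)| .
\]
Up to the constant $\zeta'(-1)$, this is the expression in~\cite[Eq.~(23)]{WZ}.

\begin{thebibliography}{ABDKS24}

\bibitem[APS01]{APS} S.~Albeverio, L.~Pastur, M.~Shcherbina, \emph{On the $1/n$ expansion for
some unitary invariant ensembles of random matrices}, Comm. Math. Phys. 224 (2001).

\bibitem[ABDKS22]{ABDKS1} A.~Alexandrov, B.~Bychkov, P.~Dunin-Barkowski, M.~Kazarian,
S.~Shadrin, \emph{A universal formula for the $x-y$ swap in topological recursion},
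arXiv:2212.00320.

\bibitem[ABDKS24]{ABDKS} A.~Alexandrov, B.~Bychkov, P.~Dunin-Barkowski, M.~Kazarian,
S.~Shadrin, \emph{Degenerate and irregular topological recursion}, arXiv:2408.02608.

\bibitem[ACC23]{ACC} Y.~Ameur, C.~Charlier, J.~Cronvall, \emph{Free energy and fluctuations in
the random normal matrix model with spectral gaps}, arXiv:2312.13904.

\bibitem[AHM15]{AHM} Y.~Ameur, H.~Hedenmalm, N.~Makarov, \emph{Random normal matrices and Ward
identities}, Ann. Probab. 43 (2015).

\bibitem[BC14]{BC} A.~Borodin, I.~Corwin, \emph{Macdonald processes}, Probab. Theory Related
Fields 158 (2014).

\bibitem[BG13]{BG} G.~Borot, A.~Guionnet, \emph{Asymptotic expansion of $\beta$ matrix models
in the one-cut regime}, Comm. Math. Phys. 317 (2013).

\bibitem[BLS26]{BLS} P.~Bourgade, P.~Le Doussal, G.~Schehr, \emph{Linear statistics in the
Coulomb gas: cumulants beyond rotational invariance}, arXiv:2610.33659.

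\bibitem[BKS23]{BKS} S.-S.~Byun, N.-G.~Kang, S.-M.~Seo, \emph{Partition functions of
determinantal and Pfaffian Coulomb gases with radially symmetric potentials}, Comm. Math.
Phys. 401 (2023).

\bibitem[BSY25]{BSY} S.-S.~Byun, S.-M.~Seo, M.~Yang, \emph{Free energy expansions of a
conditional GinUE and large deviations of the smallest eigenvalue of the LUE}, Comm. Pure
Appl. Math. 78 (2025).

\bibitem[BYY26]{BYY} S.-S.~Byun, M.~Yang, E.~Yoo, \emph{Free energy expansion of determinantal
Coulomb gases in the quadratic fields with a point charge}, arXiv:2605.29594.

\bibitem[CHM18]{CHM} D.~Chafa\"{\i}, A.~Hardy, M.~Ma\"{\i}da, \emph{Concentration for Coulomb
gases and Coulomb transport inequalities}, J. Funct. Anal. 275 (2018).

\bibitem[CEO06]{CEO} L.~Chekhov, B.~Eynard, N.~Orantin, \emph{Free energy topological
expansion for the 2-matrix model}, J. High Energy Phys. 2006, no.~12, 053.

\bibitem[EF05]{EF} P.~Elbau, G.~Felder, \emph{Density of eigenvalues of random normal
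matrices}, Comm. Math. Phys. 259 (2005).

\bibitem[EO07]{EO} B.~Eynard, N.~Orantin, \emph{Invariants of algebraic curves and topological
expansion}, Commun. Number Theory Phys. 1 (2007).

\bibitem[GJ84]{GJ} S.~M.~Girvin, T.~Jach, \emph{Formalism for the quantum Hall effect: Hilbert
space of analytic functions}, Phys. Rev. B 29 (1984).

\bibitem[HW21]{HW} H.~Hedenmalm, A.~Wennman, \emph{Planar orthogonal polynomials and boundary
universality in the random normal matrix model}, Acta Math. 227 (2021).

\bibitem[H\"or90]{Hor} L.~H\"ormander, \emph{An introduction to complex analysis in several
variables}, 3rd ed., North-Holland, 1990.

\bibitem[JMP94]{JMP} B.~Jancovici, G.~Manificat, C.~Pisani, \emph{Coulomb systems seen as
critical systems: finite-size effects in two dimensions}, J. Stat. Phys. 76 (1994).

\bibitem[KMZ05]{KMZ} I.~Krichever, A.~Marshakov, A.~Zabrodin, \emph{Integrable structure of
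the Dirichlet boundary problem in multiply-connected domains}, Comm. Math. Phys. 259 (2005).

\bibitem[Rou25]{Rou} N.~Rougerie, \emph{Free-energy variations for determinantal 2D plasmas
with holes}, arXiv:2510.01745.

\bibitem[Sic62]{Sic} J.~Siciak, \emph{On some extremal functions and their applications in the
theory of analytic functions of several complex variables}, Trans. Amer. Math. Soc. 105 (1962).

\bibitem[WZ03]{WZ} P.~Wiegmann, A.~Zabrodin, \emph{Large $N$ expansion for normal and complex
matrix ensembles}, arXiv:hep-th/0309253.

\end{thebibliography}

\end{document}
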